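\documentclass[11pt]{article}
\usepackage[hmargin=2.5cm,vmargin=2.2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\Tr{\mathrm{Tr}}
\def\Im{\mathrm{Im}}
\def\Re{\mathrm{Re}}
\def\tb{\mathrm{tb}}
\def\E{\mathcal{E}}
\def\A{\mathcal{A}}

\title{On the classification of mean-field limits for repulsive Bose gases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Hartree, cubic Schr\"odinger and Gross-Pitaevskii equations have been derived from many-body dynamics under specific scaling laws for the interaction. We show that no scaling law is needed. Let $V_N:\R^3\to[0,\infty]$ be arbitrary even pair potentials, with no condition of regularity, integrability, radial symmetry or range. The two-body problem attaches to $V_N$ a positive measure $\nu_N$. Assuming that these measures are uniformly bounded on unit balls, we prove the following principle:
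\begin{itemize}
\item[(i)] \emph{If $\nu_N\to\nu$, then all tight states of bounded energy per particle are transported, as $N\to\infty$, by the Hartree flow whose potential is the measure $\nu$.}
\item[(ii)] \emph{The mean-field limit exists if and only if $\nu_N$ converges modulo constants, and every even, positive, translation bounded measure $\nu$ occurs.}
\end{itemize}
We also obtain the limit of the energies, and show that the bound on $\nu_N$ is locally necessary for a fully supported condensate of bounded energy to exist. The proof rests on an estimate for the insertion of one particle in the gas, which is uniform over all repulsive potentials.
\end{abstract}

\tableofcontents

\section{Introduction}

A gas of $N$ bosons in $\R^3$ with pair potential $V_N$ evolves under the operator
\begin{equation}\label{HN}
H_N=\sum_{j=1}^N-\Delta_{x_j}+\sum_{1\le i<j\le N}V_N(x_i-x_j).
\end{equation}
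Mean-field theory predicts that its reduced density matrices approach, as $N\to\infty$, a solution of a hierarchy
\begin{equation}\label{hier}
i\partial_t\gamma^{(k)}=\sum_{j=1}^k[-\Delta_{x_j},\gamma^{(k)}]+\sum_{j=1}^k\Tr_{k+1}[\nu(x_j-x_{k+1}),\gamma^{(k+1)}],\qquad k\ge1,
\end{equation}
and that this solution is a superposition of solutions of
\begin{equation}\label{hartree}
i\partial_tu=-\Delta u+(\nu*|u|^2)u.
\end{equation}
One speaks of the Hartree hierarchy when $\nu$ is a function, and of the Gross-Pitaevskii hierarchy when it is a Dirac mass. The basic questions are for which sequences $(V_N)$ this prediction holds, and how $\nu$ is to be computed.

The case $V_N=w/N$, where $\nu=w$, goes back to Hepp \cite{He}, Ginibre-Velo \cite{GV} and Spohn \cite{Sp}. Singular functions $w$ were treated in \cite{BGM,EY,KP}, and general initial states by Ammari and Nier \cite{AN1,AN2}. For $V_N=N^{3\beta-1}v(N^\beta\cdot)$ with $0<\beta\le1$, the limit is a Dirac mass. Erd\H{o}s, Schlein and Yau \cite{ESY1,ESY2,ESY3} proved this for regular $v\geq 0$, including the case $\beta=1$, where correlations replace $\int v$ by $8\pi$ times the scattering length. Quantitative proofs are given in \cite{Pi,BOS,BS}, and lower dimensions are studied in \cite{AGT,JLP}. In these works the potential is a locally integrable function obeying a prescribed scaling law. The theory of ground states \cite{LSY,LS} allows hard cores, again within a prescribed scaling.

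A derivation through the BBGKY hierarchy has three steps:
\begin{description}
\item (i) Compactness of the reduced density matrices.
\item (ii) Convergence to \eqref{hier}, together with a priori bounds on the limit.
\item (iii) Uniqueness for \eqref{hier} under these bounds.
\end{description}
The last step was simplified in \cite{KM,CHPS}. Ammari, Liard and Rouffort \cite{ALR} then made it independent of the model: by a duality with Liouville equations, they reduced it to uniqueness for \eqref{hartree}. We refer to \cite{CHS,NZZ} for recent work on hierarchy and Liouville equations. Steps (i) and (ii), which are left aside in \cite{ALR}, have depended on the form of $V_N$.

\bigskip
Our purpose is to carry out these two steps for arbitrary repulsive pair potentials, and thereby to determine all the limits that they can produce. The results are as follows.
\begin{itemize}
\item \emph{Mean-field principle}: The limit dynamics is determined by a measure $\nu_N$ computed from the two-body problem. The initial states need not be condensed or correlated in any particular way, and their energies need not converge.
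\item \emph{Classification}: The convergence of $\nu_N$, modulo constants, is necessary and sufficient for the mean-field limit to exist. All even, positive, translation bounded measures are limits.
\item \emph{Energies}: The same measure governs the energy per particle. As a consequence, our only assumption on $V_N$ is necessary on every bounded set.
\end{itemize}
We give no rate of convergence, and we use the sign of $V_N$ throughout.

The proof compares the Hamiltonians of $n$ and $n-1$ particles. We insert one particle in an arbitrary state, and multiply by a product of two-body solutions which adapts it to the other particles. This operation intertwines the two Hamiltonians, up to a soft mean-field potential and an error which is small in the energy norm (Prop.~\ref{inter}). That one estimate yields the compactness, the limit equation and the a priori bounds. No higher order energy estimate is used.

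Several ingredients have a long history. Products of two-body solutions are due to Jastrow \cite{Ja}. Trading a hard potential for a soft one is the idea of Dyson's lemma \cite{Dy}, and was used for the dynamics by Pickl \cite{Pi}. Multiplying test functions by correctors is Tartar's method in homogenization. Our classification is a many-body counterpart of the theory of perforated domains of Kac \cite{Ka}, Cioranescu-Murat \cite{CM} and Dal Maso-Mosco \cite{DM}, where limits of repulsive one-body potentials are also described by measures.

\subsection{Preliminaries}

\emph{Notations}: Scalar products are antilinear on the left. For a positive measure $\nu$ on $\R^3$ we set $\|\nu\|_\tb=\sup_y\nu(B(y,1))$. Let $\mathscr N$ be the set of even positive measures with $\|\nu\|_\tb<\infty$. We write $\nu_n\to\nu$ for vague convergence with $\sup_n\|\nu_n\|_\tb<\infty$. Bounded sequences in $\mathscr N$ have convergent subsequences.

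The norm of $\ell^pL^q$ is the $\ell^p$ norm of the sequence $(\|g\|_{L^q(z+[0,1]^3)})_{z\in\Z^3}$. One has
\begin{equation}\label{young}
H^1\subset\ell^2L^6,\qquad \|\nu*g\|_{\ell^\infty L^q}\le C\|\nu\|_\tb\|g\|_{\ell^1L^q}.
\end{equation}
By density of $C_c$, if $\nu_n\to\nu$ and $g\in\ell^1L^q$ with $q<\infty$, then $\nu_n*g\to\nu*g$ in $L^q_{\rm loc}$. Finally, $G_\kappa(x)=e^{-\kappa|x|}/(4\pi|x|)$ is the Green function of $\kappa^2-\Delta$.

\bigskip\noindent
\emph{Effective potential}: Let $V:\R^3\to[0,\infty]$ be a Borel function and $(B_s)$ the Brownian motion generated by $2\Delta$. Define
\begin{equation}\label{FK}
\omega_V(x)=1-2\int_0^\infty e^{-2t}\,\mathbb E_x\Big[e^{-\int_0^tV(B_s)ds}\Big]dt,\qquad m_V=2(1-\Delta)\omega_V.
\end{equation}
The function $\omega_V$ takes values in $[0,1]$ and increases with $V$. We call $V$ \emph{regular} if it is bounded with compact support. In that case the Feynman-Kac formula gives
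\[
\omega_V=(-2\Delta+2+V)^{-1}V,\qquad m_V=V(1-\omega_V)\ge0.
\]
In general, the regular potentials $V^L=\min(V,L)1_{|x|\le L}$ satisfy $\omega_{V^L}\uparrow\omega_V$. Hence $m_V$ is a positive measure, the vague limit of $m_{V^L}$. Testing \eqref{FK} with a cutoff, and using $\omega_V=\frac12G_1*m_V$, we get
\begin{equation}\label{compare}
C^{-1}m_V(B(y,1))\le\int_{B(y,2)}\omega_V\le C\int e^{-|y-z|}\,dm_V(z).
\end{equation}
From now on $V_N:\R^3\to[0,\infty]$ is an even Borel function, and
\[
\nu_N:=N\,m_{V_N}.
\]
The index $N$ may run over any infinite set of integers. Our assumption on the interaction is
\begin{equation}\label{A1}\tag{A1}
\sup_N\|\nu_N\|_\tb<\infty.
\end{equation}

\bigskip\noindent
\emph{Many-body dynamics}: A state is a unit vector $\Psi_N\in L^2_s(\R^{3N};\ell^2)$, symmetric in the $N$ variables. The values in $\ell^2$ account for mixed states and play no other role. Let $h_N$ be the quadratic form of \eqref{HN}, defined on the functions of $H^1$ with finite potential energy. It is closed, and defines the self-adjoint operator $H_N$ in the closure of its domain. We consider states such that
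\begin{equation}\label{A2}\tag{A2}
\sup_NN^{-1}h_N(\Psi_N)<\infty,
\end{equation}
and denote by $\varrho_N^{(k)}(t)$ the reduced density matrices, of trace one, of $\Psi_N(t)=e^{-itH_N}\Psi_N$.

\bigskip\noindent
\emph{Symmetric hierarchies}: We recall the quantum de Finetti theorem in its weak form \cite{AN1,LNR}, \cite[Prop.~2.3]{ALR}. Any sequence of states has a subsequence along which
\begin{equation}\label{dF}
\varrho_N^{(k)}\overset{*}{\rightharpoonup}\int|u^{\otimes k}\rangle\langle u^{\otimes k}|\,d\mu(u),\qquad k\ge1,
\end{equation}
for a unique $U(1)$-invariant probability measure $\mu$ on the unit ball of $L^2(\R^3)$. We call $\mu$ the de Finetti measure. The convergence holds in trace norm if and only if $\mu$ is carried by the unit sphere \cite[Prop.~2.4]{ALR}. We say that $\Psi_N$ \emph{condenses on} a unit vector $u$ if $\varrho_N^{(1)}\to|u\rangle\langle u|$; then $\mu$ is the uniform measure on $\{e^{i\theta}u\}$.

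We use the uniqueness principle of \cite{ALR} in the following form. Identity \eqref{mom} is the hierarchy equation of that paper tested on $\phi^{\otimes k}$, and the two are equivalent by polarization.

\begin{thm}[{\cite[Thm.~1.4]{ALR}}]\label{ALR}
Let $I\ni0$ be a bounded open interval. Let $v:H^1\to H^{-1}$ be Borel, bounded on bounded sets, and such that $v(e^{i\theta}u)=e^{i\theta}v(u)$. Assume that solutions of $\dot u=v(u)$ in $L^\infty(I;H^1)\cap W^{1,\infty}(I;H^{-1})$ are determined by their value at one time. Let $(\mu_t)_{t\in I}$ be $U(1)$-invariant probability measures on the unit ball of $L^2$, carried by a fixed ball of $H^1$, for which the operators on the right of \eqref{dF} are weak-$*$ continuous in $t$. If
\begin{equation}\label{mom}
\int|\langle\phi,u\rangle|^{2k}\,d(\mu_t-\mu_0)=2k\int_0^t\!\!\int|\langle\phi,u\rangle|^{2k-2}\,\Re\big[\langle u,\phi\rangle\langle\phi,v(u)\rangle\big]\,d\mu_s\,ds
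\end{equation}
for all $k\ge1$, $\phi\in H^1$ and $t\in I$, then $(\mu_t)$ is determined by $\mu_0$.
\end{thm}

\bigskip\noindent
\emph{Initial value problem}: For $\nu\in\mathscr N$, the energy of \eqref{hartree} is
\[
\E_\nu(u)=\|\nabla u\|^2+\frac12\int(\nu*|u|^2)|u|^2.
\]
By \eqref{young} it is locally Lipschitz on $H^1$, uniformly for bounded $\|\nu\|_\tb$, and $\E_{\nu_n}(u)\to\E_\nu(u)$ when $\nu_n\to\nu$. The next result is proved in the Appendix.

\begin{prop}\label{flow}
Let $\nu\in\mathscr N$ and $u_0\in H^1$. Equation \eqref{hartree} has a global solution $\Phi^\nu_t(u_0)$ with datum $u_0$. It is unique in $L^\infty(I;H^1)\cap W^{1,\infty}(I;H^{-1})$ for every bounded interval $I\ni0$. The $L^2$ norm is conserved and $\|\nabla\Phi_t^\nu(u_0)\|^2\le\E_\nu(u_0)$. The map $\Phi^\nu_t$ is $L^2$-continuous on bounded sets of $H^1$. If $\nu_n\to\nu$, then $\Phi^{\nu_n}_t(u_0)\to\Phi^\nu_t(u_0)$ in $L^2$.
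\end{prop}

\subsection{Highlighted results}

Our first theorem also covers states which lose mass at infinity, provided that the interaction decays:
\begin{equation}\label{A3}\tag{A3}
\lim_{R\to\infty}\limsup_{N\to\infty}\sup_{|y|\ge R}\nu_N(B(y,1))=0.
\end{equation}

\begin{thm}[Mean-field principle]\label{main}
Assume \eqref{A1} and $\nu_N\to\nu$. Let $(\Psi_N)$ satisfy \eqref{A2} and have de Finetti measure $\mu_0$. Suppose that $\mu_0$ is carried by the unit sphere of $L^2$, or that \eqref{A3} holds. Then $\mu_0(H^1)=1$ and, for all $t\in\R$ and $k\ge1$,
\begin{equation}\label{limit}
\varrho_N^{(k)}(t)\overset{*}{\rightharpoonup}\int|\Phi_t^\nu(u)^{\otimes k}\rangle\langle\Phi_t^\nu(u)^{\otimes k}|\,d\mu_0(u).
\end{equation}
In the first case the convergence holds in trace norm.
\end{thm}

\begin{thm}[Classification]\label{class}
\ 
\begin{itemize}
\item[(i)] Every $\nu\in\mathscr N$ is the limit of $\nu_N$ for some potentials $V_N$ which satisfy \eqref{A1} and take only the values $0$ and $\infty$.
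\item[(ii)] Under \eqref{A1}, the following are equivalent.
\begin{itemize}
\item[(a)] For every sequence satisfying \eqref{A2}, if all the $\varrho_N^{(k)}(0)$ converge in trace norm, then so do all the $\varrho^{(k)}_N(t)$, for all $t$.
\item[(b)] For some sequence satisfying \eqref{A2} and condensing on $g=\pi^{-3/4}e^{-|x|^2/2}$, the operators $\varrho_N^{(1)}(t)$ converge for all $t$ near $0$.
\item[(c)] Any two limit points of $(\nu_N)$ differ by a multiple of the Lebesgue measure.
\end{itemize}
\item[(iii)] Under \eqref{A1} alone, if $(\Psi_N)$ satisfies \eqref{A2} and condenses on $u$, then for all $t$ and $k$,
\[
\Tr\,\Big|\varrho_N^{(k)}(t)-|\Phi_t^{\nu_N}(u)^{\otimes k}\rangle\langle\Phi_t^{\nu_N}(u)^{\otimes k}|\Big|\to0.
\]
\end{itemize}
\end{thm}

\begin{thm}[Energies]\label{energy}
Let $u\in H^1$ be a unit vector.
\begin{itemize}
\item[(i)] Assume \eqref{A1}. Every sequence condensing on $u$ satisfies
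\[
\liminf_N\big(N^{-1}h_N(\Psi_N)-\E_{\nu_N}(u)\big)\ge0,
\]
and there is one for which this difference tends to $0$.
\item[(ii)] Let $(V_N)$ be arbitrary. If $u\ne0$ almost everywhere and some sequence satisfying \eqref{A2} condenses on $u$, then the potentials $V_N1_{|x|\le R}$ satisfy \eqref{A1} for every $R$.
\end{itemize}
\end{thm}

In particular, for potentials of uniformly bounded range, \eqref{A1} holds if and only if there is a Gaussian condensate of bounded energy per particle. Since $\nu$ is not required to decay, lower dimensions are special cases.

\begin{cor}\label{low}
In dimension one or two, with the same definition \eqref{FK}, Theorem \ref{main} holds for measures $\mu_0$ carried by the unit sphere.
\end{cor}

\subsection{Examples}

\noindent\emph{Hartree potentials}: Let $V_N=w/N$, with $w\ge0$ even and uniformly locally integrable. Then $\nu_N=w(1-\omega_{V_N})$ and $\omega_{V_N}\le G_1*w/(2N)$, so that $\nu=w$. This includes $w=|x|^{-s}$ for all $0<s<3$, where \eqref{A3} holds as well.

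\medskip\noindent\emph{Contact potentials}: For regular $V$, the function $\omega_V$ is the minimizer in
\[
m_V(\R^3)=\inf_{\eta\in H^1}\int2|\nabla\eta|^2+2\eta^2+V(1-\eta)^2,
\]
and this formula extends to all $V$ by monotone convergence. Let $V_N=N^{3\beta-1}v(N^\beta\cdot)$. Scaling gives $\nu=(\int v)\delta_0$ if $0<\beta<1$ and $v\in L^1$. If $\beta=1$ and $v$ is integrable outside some ball, it gives $\nu=8\pi\mathfrak a\,\delta_0$, where $8\pi\mathfrak a=\inf_\eta\int2|\nabla\eta|^2+v(1-\eta)^2$. Thus the Gross-Pitaevskii equation is obtained for hard spheres, and for hard cores of any even shape.

\medskip\noindent\emph{Perforated interactions}: Suppose that $x_i-x_j$ is only required to avoid the balls $B(y,\alpha_y/N)$, $y\in\varepsilon\Z^3$, with $\alpha_y=\alpha_{-y}$ bounded. We show in Subsect.~\ref{sub.class} that $\nu=8\pi\sum_y\alpha_y\delta_y$. Letting $\varepsilon$ decrease slowly with $N$, one obtains for instance the Coulomb potential from a gas with no potential energy at all.

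\section{The two-body problem}

We need correlations of short range, which we obtain by adding a large mass $\kappa\ge1$ to the two-body problem. For regular even $V$, set
\[
\mathcal R_\kappa=(-2\Delta+2\kappa^2+V)^{-1},\qquad\omega_\kappa=\mathcal R_\kappa V,\qquad f_\kappa=1-\omega_\kappa,\qquad m_\kappa=Vf_\kappa.
\]
By the maximum principle, $0\le\omega_\kappa\le1$ and $\omega_\kappa$ increases with $V$. This function is even, with bounded gradient and bounded Laplacian, and
\begin{equation}\label{scat}
(-2\Delta+V)f_\kappa=2\kappa^2\omega_\kappa,\qquad\omega_\kappa=\tfrac12G_\kappa*m_\kappa.
\end{equation}
Expanding $\Delta(\omega_\kappa^2)$, we also find
\begin{equation}\label{density}
2|\nabla\omega_\kappa|^2+Vf_\kappa^2=m_\kappa+\Delta(\omega_\kappa^2)-2\kappa^2\omega_\kappa^2.
\end{equation}
The effective potential depends little on $\kappa$.

\begin{lem}\label{kappa}
Let $V$ be regular with $N\|m_V\|_\tb\le M$. Then $\omega_\kappa\le\omega_1$, $m_\kappa\ge m_V$, and
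\[
N\|m_\kappa-m_V\|_\tb\le C_M\,\kappa^2N^{-1/2}.
\]
\end{lem}
\begin{proof}
We have $\omega_1-\omega_\kappa=2(\kappa^2-1)\mathcal R_\kappa\omega_1\ge0$ and $m_\kappa-m_V=V(\omega_1-\omega_\kappa)$. Let $e_y(x)=e^{-|x-y|}$. Since $(\kappa^2-\Delta)e_y\ge0$, the maximum principle gives $\mathcal R_\kappa(Ve_y)\le e_y$. Also $\mathcal R_\kappa(Ve_y)\le\omega_\kappa\le\omega_1$. Therefore
\[
\int e_y(m_\kappa-m_V)\le2\kappa^2\int\omega_1\,\mathcal R_\kappa(Ve_y)\le2\kappa^2\int\omega_1^{3/2}e_y^{1/2}\le C_M\,\kappa^2N^{-3/2},
\]
because $N\omega_1=\frac12G_1*(Nm_V)$ is bounded in $\ell^\infty L^{3/2}$.
\end{proof}

Our estimates will involve $V$ only through $M$. This allows us to work with regular potentials.

\begin{lem}\label{reduce}
Assume \eqref{A1} and let $\Psi_N$ be in the form domain of $H_N$. There are regular even potentials $V_N'\le V_N$, satisfying \eqref{A1}, such that $\nu_N'-\nu_N\to0$ in distributions and
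\[
\sup_{|t|\le N}\|e^{-itH_N'}\Psi_N-e^{-itH_N}\Psi_N\|\le1/N.
\]
If $(V_N)$ satisfies \eqref{A3}, then so does $(V_N')$.
\end{lem}
\begin{proof}
Take $V_N'=V_N^{L_N}$. The conditions \eqref{A1} and \eqref{A3} are inherited, by \eqref{compare} and the monotonicity of $\omega_V$. For fixed $N$, as $L\to\infty$, the functions $\omega_{V_N^L}$ converge in $L^1(B(0,N))$ and the quadratic forms increase to $h_N$. By the monotone convergence theorem for forms which need not be densely defined \cite{Si}, the resolvents converge strongly on the closure of the domain of $h_N$. Hence so do the unitary groups, uniformly on bounded time intervals. It suffices to choose $L_N$ large enough.
\end{proof}

\section{Insertion of one particle}\label{sec.ins}

In this section $V$ is regular and even, and
\[
N\|m_V\|_\tb\le M,\qquad1\le\kappa\le N^{1/4},\qquad N\ge8,\qquad N/2\le n\le N.
\]
We drop the index $\kappa$ from $\omega$, $f$ and $m$. By Lemma \ref{kappa}, $N\|m\|_\tb\le C$. We fix $\phi\in C_c^\infty(\R^3)$, supported in a ball $B$. Constants depend on $M$ and $\phi$, but not on $V$, $\kappa$, $n$ or $N$.

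Let $H_n$ be the Hamiltonian of $n$ particles with potential $V$, and set
\[
K_n=1+H_n/N,\qquad\|\Psi\|_\pm=\|K_n^{\pm1/2}\Psi\|.
\]
Operator norms are written $\|\cdot\|_{+\to-}$, and so on, with $0$ standing for $L^2$. We write the variables as $(x,X)$, with $X=(x_1,\dots,x_{n-1})$, and put
\[
\|\Theta\|_{[q]}^2=\int\|\Theta(\cdot,X)\|_{L^q}^2\,dX.
\]
For symmetric $\Psi$, Sobolev's inequality gives
\begin{equation}\label{sob}
\|\Psi\|_{[6]}\le C\|\nabla_x\Psi\|\le C\|\Psi\|_+.
\end{equation}

\subsection{Three-body estimates}

Let $\omega_j$, $\nabla\omega_j$, $f_j$, $V_j$ be the values of $\omega$, $\nabla\omega$, $f$, $V$ at $x-x_j$. Define
\[
F=\prod_jf_j,\qquad S=\sum_j\omega_j,\qquad W=\sum_jV_j.
\]
Let $F_j$ and $F_{jl}$ denote the product $F$ with one or two factors omitted. By \eqref{scat},
\begin{equation}\label{eqF}
\Big(-\Delta_x-\sum_j\Delta_{x_j}+W\Big)F=2\kappa^2S-2E-R,\qquad
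\Big(-\Delta_x+\frac12W\Big)F=\kappa^2S-E-R,
\end{equation}
where
\[
E=\kappa^2\sum_j\omega_j(1-F_j),\qquad R=\sum_{j\ne l}\nabla\omega_j\cdot\nabla\omega_l\,F_{jl}.
\]
Set $\sigma=\sum_jm(\cdot-x_j)$, so that $\|\sigma\|_\tb\le C$ for all $X$. With $\lambda(x)=\kappa+|x|^{-1}$ we have $|\nabla G_\kappa|=\lambda G_\kappa$, and thus
\[
S=\tfrac12G_\kappa*\sigma,\qquad|\nabla_xF|\le\sum_j|\nabla\omega_j|\le p:=\tfrac12(\lambda G_\kappa)*\sigma.
\]
For $sq<3$ and any positive measure $\tau$, Minkowski's inequality gives
\[
\big\|(|\cdot|^{-s}e^{-\kappa|\cdot|/2})*\tau\big\|_{L^q(B)}\le C\kappa^{s-3/q}\|\tau\|_\tb.
\]
Since $0\le1-F\le\min(1,S)$, we obtain the following bounds in $L^q(B)$, uniformly in $X$:
\begin{equation}\label{basic}
\begin{aligned}
&\|S\|_1\le C\kappa^{-2},&&\|S\|_{6/5}\le C\kappa^{-3/2},&&\|S\|_2+N\|\omega_j\|_2\le C\kappa^{-1/2},\\
&\|1-F\|_2\le C\kappa^{-1},\quad&&N\|\nabla\omega_j\|_1\le C\kappa^{-1},\quad&&\|p\|_{6/5}+N\|\nabla\omega_j\|_{6/5}\le C\kappa^{-1/2}.
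\end{aligned}
\end{equation}

The terms $R$ and $E$ involve three particles. They are controlled by the energy because the product of the remaining factors is small wherever particles accumulate.

\begin{lem}\label{three}
For every symmetric function $\Xi$ of $X$,
\[
\|1_B(|R|+E)\,\Xi\|_{[6/5]}\le C\kappa^{-1/6}\|\Xi\|_+.
\]
\end{lem}
\begin{proof}
\emph{Step 1.} We claim that, uniformly in $X$,
\begin{equation}\label{hed}
\|p\,e^{-S}\|_{L^{3/2}(B)}+\kappa\|\min(1,S)\|_{L^{3/2}(B)}\le C\kappa^{-1/3}.
\end{equation}
The second term is at most $\kappa\|S\|_{L^1(B)}^{2/3}\le C\kappa^{-1/3}$. For the first one, let $r_i=2^{-i}/\kappa$ and write
\[
p\le2\kappa S+\sum_{i\ge0}p_i,\qquad p_i=\tfrac12\big(|\cdot|^{-1}G_\kappa1_{r_{i+1}<|\cdot|\le r_i}\big)*\sigma.
\]
We have $Se^{-S}\le\min(1,S)$. Moreover $\|p_i\|_{L^1(B)}\le Cr_i$, and $p_ie^{-S}\le2r_i^{-1}Se^{-S}\le2r_i^{-1}$. Hence $\|p_ie^{-S}\|_{L^{3/2}(B)}\le Cr_i^{1/3}$, and \eqref{hed} follows by summation.

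\medskip\noindent\emph{Step 2.} Define
\begin{align*}
A(\xi,\zeta)&=1_{|\xi|\le|\zeta|}\,\lambda(\xi)G_\kappa(\xi)\,\lambda(\zeta)^2G_\kappa(\zeta),\\
\A(x,X)&=\sum_{j\ne l}\iint A(x-x_j-y,\,x-x_l-z)\,m(y)m(z)\,dy\,dz.
\end{align*}
We show that
\begin{equation}\label{RE}
R^2\le C\,p\,e^{-S}\A,\qquad E^2\le C\kappa\min(1,S)\,\A.
\end{equation}
Insert $|\nabla\omega|\le\frac12(\lambda G_\kappa)*m$ in $\sum_{j\ne l}|\nabla\omega_j||\nabla\omega_l|$. By symmetry we may restrict to $|\xi|\le|\zeta|$, at the cost of a factor $2$. On this set,
\[
\lambda(\xi)G_\kappa(\xi)\,\lambda(\zeta)G_\kappa(\zeta)=\big[\lambda(\xi)G_\kappa(\xi)G_\kappa(\zeta)\big]^{1/2}A(\xi,\zeta)^{1/2}.
\]
The Cauchy-Schwarz inequality therefore bounds the sum by $C(pS\A)^{1/2}$. As $F_{jl}\le e^{2-S}$, this proves the first inequality.

For the second, let $\Sigma=\sum_{j\ne l}\omega_j\omega_l$. From $\lambda\ge\kappa$ we get $\kappa^3\Sigma\le C\A$. From $1-F_j\le\min(1,\sum_{l\ne j}\omega_l)$ we get $E\le\kappa^2\min(S,\Sigma)$. Finally,
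\[
\min(S,\Sigma)^2\le2\Sigma\min(1,S).
\]
This is clear for $S\le2$. For $S\ge2$ it follows from $\Sigma\ge S^2-S\ge S^2/2$.

By \eqref{hed}, \eqref{RE} and H\"older's inequality with $\frac53=\frac23+1$,
\begin{equation}\label{REnorm}
\big\||R|+E\big\|_{L^{6/5}(B)}^2\le C\kappa^{-1/3}\int_B\A\,dx.
\end{equation}

\medskip\noindent\emph{Step 3.} We have $A(\xi,\zeta)\le C\,1_{|\xi|\le|\zeta|}|\xi|^{-2}|\zeta|^{-3}e^{-(|\xi|+|\zeta|)/2}$. On the support of $A$, $|\zeta|\ge\max(|\xi|,|\xi-\zeta|/2)$. Consequently,
\[
\int_BA(x-y',x-z')\,dx\le C\,\frac{e^{-|y'|/2}e^{-|z'|/2}}{|y'-z'|^2}.
\]
Using the symmetry of $\Xi$, and then Hardy's inequality in $x_1$ for the function $e^{-|x_1+y|/4}\Xi$, we find
\begin{align*}
\int|\Xi|^2\int_B\A\,dx\,dX
&\le CN^2\iint m(y)m(z)\int\frac{e^{-|x_1+y|/2}e^{-|x_2+z|/2}}{|x_1+y-x_2-z|^2}\,|\Xi|^2\,dX\,dy\,dz\\
&\le C\big(N\|m\|_\tb\big)^2\big(\|\Xi\|^2+\|\nabla_{x_1}\Xi\|^2\big)\le C\|\Xi\|_+^2.
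\end{align*}
Together with \eqref{REnorm}, this proves the lemma.
\end{proof}

\subsection{Intertwining}

We define three operators from symmetric functions of $n$ particles to those of $n-1$ particles:
\[
a\Psi=\int\overline{\phi}\,\Psi\,dx,\qquad b\Psi=\int\overline{\phi}\,F\,\Psi\,dx,\qquad c\Psi=\int\overline{(-\Delta\phi+2\kappa^2S\phi)}\,\Psi\,dx.
\]
The first is the annihilation operator, normalized so that $\|a\|_{0\to0}$ and $\|a\|_{+\to+}$ are at most $\|\phi\|$. We write $a(\phi)$ and $b(\phi)$ when $\phi$ varies. Observe that
\begin{equation}\label{soft}
2\kappa^2S=\frac1N\sum_jU(x-x_j),\qquad U=2\kappa^2N\omega=\kappa^2G_\kappa*(Nm).
\end{equation}
Thus $c$ is what $aH_n-H_{n-1}a$ would be for the soft potential $U/N$.

\begin{prop}\label{inter}
One has
\begin{equation}\label{abc}
\|b-a\|_{0\to0}+\|b-a\|_{+\to+}\le C\kappa^{-1},\qquad\|b\|_{-\to-}\le C,\qquad\|c\|_{+\to0}\le C\kappa^{1/2},
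\end{equation}
and
\begin{equation}\label{comm}
bH_n-H_{n-1}b=c+r,\qquad\|r\|_{+\to-}\le C\kappa^{-1/6}.
\end{equation}
\end{prop}
\begin{proof}
The bounds on $\|b-a\|_{0\to0}$ and $\|c\|_{+\to0}$ follow from \eqref{basic} and \eqref{sob}. The operator $b-a$ commutes with multiplication by functions of $X$, in particular with the potential energy of the $n-1$ particles. Moreover,
\[
\big\|[\nabla_{x_j},b-a]\Psi\big\|\le C\sup_X\|\nabla\omega_j\|_{L^{6/5}(B)}\|\Psi\|_{[6]}\le CN^{-1}\|\Psi\|_+.
\]
This gives the bound on $\|b-a\|_{+\to+}$.

The adjoint $b^*\Xi$ is the symmetrization of $F\phi\,\Xi$, and symmetrization is an orthogonal projection which commutes with $H_n$. Testing \eqref{density} with a cutoff and using \eqref{basic}, we get $\int_B(|\nabla\omega_j|^2+V_jf_j^2)\,dx\le C/N$. Since $|\nabla_xF|^2\le N\sum_j|\nabla\omega_j|^2$, it follows that
\[
\int_B\Big(|\nabla_xF|^2+\sum_j|\nabla_{x_j}F|^2+WF^2\Big)dx\le CN.
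\]
Hence $h_n(F\phi\,\Xi)\le Ch_{n-1}(\Xi)+CN\|\Xi\|^2$. So $b^*$ is bounded for $\|\cdot\|_+$, which means that $b$ is bounded for $\|\cdot\|_-$.

Now let $\Xi\in H^2$ be symmetric. Then $F\phi\,\Xi\in H^2$, and by \eqref{eqF},
\[
H_n(F\phi\,\Xi)-F\phi\,H_{n-1}\Xi=(-\Delta\phi+2\kappa^2S\phi)\,\Xi+\Upsilon,
\]
where
\[
\Upsilon=\big[(1-F)\Delta\phi-2\nabla_xF\cdot\nabla\phi-(2E+R)\phi\big]\Xi-2\phi\sum_j\nabla_{x_j}F\cdot\nabla_{x_j}\Xi.
\]
We estimate $\|\Upsilon\|_{[6/5]}$. By \eqref{basic}, the first two terms contribute at most $C\kappa^{-1/2}\|\Xi\|$, and the last one at most
\[
C\kappa^{-1/2}N^{-1}\sum_j\|\nabla_{x_j}\Xi\|\le C\kappa^{-1/2}\|\Xi\|_+.
\]
Lemma \ref{three} handles $E$ and $R$. Thus $\|\Upsilon\|_{[6/5]}\le C\kappa^{-1/6}\|\Xi\|_+$. Since $\langle\Xi,r\Psi\rangle=\langle\Upsilon,\Psi\rangle$, we obtain \eqref{comm} from \eqref{sob} and the density of $H^2$.
\end{proof}

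Iterating \eqref{comm} gives, for $k\le N/2$,
\begin{equation}\label{iter}
b^kH_N-H_{N-k}b^k=\sum_{l=1}^kb^{k-l}(c+r)b^{l-1},
\end{equation}
as operators from $\|\cdot\|_+$ to $\|\cdot\|_-$. The same formula holds with a different $\phi$ in each factor.

\section{Convergence of the hierarchy}

In Subsections \ref{sub.reg} and \ref{sub.lim}, the potentials $V_N$ are regular and satisfy \eqref{A1}, and the states have bounded spectrum:
\begin{equation}\label{spec}
\Psi_N\in\mathrm{Ran}\,1(H_N\le\Lambda N).
\end{equation}
This property is preserved by the evolution. Constants may now depend on $\Lambda$ and $k$.

\subsection{A priori bounds}\label{sub.reg}

\begin{lem}\label{support}
Under \eqref{spec}, any de Finetti measure $\mu$ is carried by $\{\|u\|_{H^1}^2\le2L\}$, where $L=1+\Lambda$.
\end{lem}
\begin{proof}
Let $(\phi_i)\subset C_c^\infty$ be an orthonormal basis of $H^{-1}$, so that $\sum_i|\langle\phi_i,u\rangle|^2=\|u\|_{H^1}^2$. Take $\kappa=N^{1/4}$ and $D=b(\phi_{i_1})\cdots b(\phi_{i_k})$. We first show that $D$ almost preserves \eqref{spec}. Put
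\[
P=1(K_N\le L),\qquad P'=1(K_{N-k}\ge2L),\qquad Y=K_{N-k}^{1/2}P'DP.
\]
The operator $Y$ is bounded, by \eqref{abc}, and
\[
Y-K_{N-k}^{-1}P'\,Y\,K_NP=K_{N-k}^{-1/2}P'(K_{N-k}D-DK_N)P.
\]
The second term on the left has norm at most $\frac12\|Y\|$. By \eqref{iter} and Prop.~\ref{inter}, the right side has norm at most $C\kappa^{1/2}/N$. Hence $\|Y\|\to0$, and $\|D\Psi_N\|_+^2\le2L\|D\Psi_N\|^2+o(1)$.

By \eqref{abc}, the same inequality holds for $\Theta=a(\phi_{i_1})\cdots a(\phi_{i_k})\Psi_N$ in place of $D\Psi_N$. Thus, for any $J$,
\[
\sum_{i\le J}\|a(\phi_i)\Theta\|^2\le\|\Theta\|^2+\|\nabla_{x_1}\Theta\|^2\le\frac N{N-k}\|\Theta\|_+^2\le2L\|\Theta\|^2+o(1).
\]
Sum over $i_1,\dots,i_k\le J$ and let $N\to\infty$. With $q(u)=\sum_{i\le J}|\langle\phi_i,u\rangle|^2$, \eqref{dF} yields $\int q^{k+1}d\mu\le2L\int q^kd\mu$ for all $k\ge1$. So $q\le2L$ almost everywhere, and we let $J\to\infty$.
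\end{proof}

\subsection{The limit equation}\label{sub.lim}

\begin{prop}\label{conv}
Suppose that $\nu_N\to\nu$, and that the states \eqref{spec} have de Finetti measure $\mu_0$. Assume either \eqref{A3}, or that for every $t$,
\begin{equation}\label{tight}
\lim_{R\to\infty}\limsup_{N\to\infty}\|1_{|x_1|\ge R}\Psi_N(t)\|=0.
\end{equation}
Then \eqref{limit} holds.
\end{prop}
\begin{proof}
\emph{Step 1: an approximate hierarchy.} Fix $\phi\in C_c^\infty$ and $k$, and write $\Psi=\Psi_N(t)$. Since $\langle b^k\Psi,H_{N-k}b^k\Psi\rangle$ is real, \eqref{iter} gives
\[
\frac d{dt}\|b^k\Psi\|^2=2\,\Im\langle b^k\Psi,b^kH_N\Psi\rangle=2\sum_{l=1}^k\Im\langle b^k\Psi,b^{k-l}(c+r)b^{l-1}\Psi\rangle.
\]
By Prop.~\ref{inter}, the terms containing $r$ are $O(\kappa^{-1/6})$. Replacing $b$ by $a$ in the other terms costs $O(\kappa^{-1}\kappa^{1/2})$. Hence, for $1\le\kappa\le N^{1/4}$,
\begin{equation}\label{approx}
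\Big|\|a^k\Psi_N(t)\|^2-\|a^k\Psi_N(t')\|^2-2\sum_{l=1}^k\int_{t'}^t\Im\,I_l(s)\,ds\Big|\le C\kappa^{-1}+C\kappa^{-1/6}|t-t'|,
\end{equation}
where
\[
I_l(s)=\langle a^k\Psi_N(s),a^{k-l}c\,a^{l-1}\Psi_N(s)\rangle,\qquad|I_l(s)|\le C\kappa^{1/2}.
\]

\medskip\noindent\emph{Step 2: compactness.} By \eqref{approx}, the functions $t\mapsto\langle\phi^{\otimes k},\varrho_N^{(k)}(t)\phi^{\otimes k}\rangle$ are asymptotically equicontinuous. We use a diagonal argument, density in $\phi$, and polarization. Any subsequence then has a further subsequence along which $\varrho_N^{(k)}(t)$ converges weak-$*$, for all $k$ and $t$, to limits which are weak-$*$ continuous in $t$. Let $\mu_t$ be the de Finetti measures. By Lemma \ref{support}, they are carried by a fixed ball of $H^1$.

\medskip\noindent\emph{Step 3: the limit $N\to\infty$ at fixed $\kappa$.} Let $U_N$ be the potential \eqref{soft} associated with $V_N$. By Lemma \ref{kappa}, $Nm\to\nu$. Hence $U_N$ is bounded in $\ell^\infty L^2$ and converges in $L^2_{\rm loc}$ to $U_\infty=\kappa^2G_\kappa*\nu$.

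Let $Q=|\phi^{\otimes k}\rangle\langle\phi^{\otimes k}|$ act on the first $k$ variables. For a function $w$, a set $\Omega\subset\R^3$, and indices $l\le k$ and $j\ne l$, the Cauchy-Schwarz inequality in $x_l$ gives
\begin{equation}\label{Qw}
\|Q\,w(x_l-x_j)1_\Omega(x_j)\|\le C\sup_{y\in\Omega}\|w(\cdot-y)\|_{L^2(B)}.
\end{equation}
By \eqref{soft}, \eqref{Qw} and the symmetry of $\Psi_N$,
\[
I_l=\Tr\big[\varrho_N^{(k)}Q(-\Delta_{x_1})\big]+\Tr\big[\varrho_N^{(k+1)}Q\,U_N(x_1-x_{k+1})\big]+O_\kappa(1/N).
\]
The operator $Q(-\Delta_{x_1})$ has rank one, so the first term converges.

In the second term, consider the part where $|x_{k+1}|\ge R$. By \eqref{Qw} it is at most
\[
C\sup_{|y|\ge R}\|U_N(\cdot-y)\|_{L^2(B)}\;\|1_{|x_1|\ge R}\Psi_N(s)\|.
\]
This tends to $0$ when $N\to\infty$ and then $R\to\infty$. Indeed, either \eqref{tight} applies, or \eqref{A3} does, since $U_N\le\kappa^2G_1*\nu_N$ by Lemma \ref{kappa}.

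In the part where $|x_{k+1}|<R$, we may replace $U_N$ by $U_\infty$, again by \eqref{Qw}. We may also insert on the right the projection $\Pi=1(|\nabla_{x_{k+1}}|\le R')$, with an error $O_\kappa(1/R')$, because the kinetic energy per particle is bounded. The operator $Q\,U_\infty(x_1-x_{k+1})1_{|x_{k+1}|<R}\,\Pi$ has a square integrable kernel, so \eqref{dF} applies to it. Letting $R'$ and $R$ tend to infinity, we obtain
\[
I_l(s)\to\int|\langle\phi,u\rangle|^{2k-2}\langle u,\phi\rangle\,\big\langle\phi,-\Delta u+(U_\infty*|u|^2)u\big\rangle\,d\mu_s(u).
\]

\medskip\noindent\emph{Step 4: the limit $\kappa\to\infty$.} For $u$ in a ball of $H^1$, the function $\nu*|u|^2$ is bounded in $\ell^\infty L^3$ by \eqref{young}. Since $\kappa^2G_\kappa$ is an approximate identity, $U_\infty*|u|^2$ stays bounded in this space and converges to $\nu*|u|^2$ in $L^3_{\rm loc}$. We pass to the limit in \eqref{approx} by dominated convergence, first in $N$ and then in $\kappa$. This gives \eqref{mom} with
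\[
v(u)=-i\big(-\Delta u+(\nu*|u|^2)u\big),
\]
for $\phi\in C_c^\infty$, and then for $\phi\in H^1$ by density.

By Prop.~\ref{flow} and the chain rule, the curve $(\Phi_t^\nu)_\sharp\mu_0$ satisfies the same equation and the other assumptions of Theorem \ref{ALR}. Hence $\mu_t=(\Phi_t^\nu)_\sharp\mu_0$. As this limit does not depend on the subsequence, \eqref{limit} follows.
\end{proof}

\subsection{Removal of the spectral cutoff}

\noindent{\bf Proof of Thm.~\ref{main}}:
By Lemma \ref{reduce} we may assume that the $V_N$ are regular. Lower semicontinuity and \eqref{A2} give $\int\|\nabla u\|^2d\mu_0<\infty$.

Choose $\chi\in C_c^\infty(-1,1)$ with $0\le\chi\le1$ and $\chi=1$ on $[0,1/2]$. For large $\Lambda$, let $\Psi_N^\Lambda$ be the normalization of $\chi(H_N/(\Lambda N))\Psi_N$. It satisfies \eqref{spec}, and by \eqref{A2},
\begin{equation}\label{close}
\|\Psi_N^\Lambda(t)-\Psi_N(t)\|\le C\Lambda^{-1/2},
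\end{equation}
with $C$ independent of $\Lambda$, $N$ and $t$.

Suppose that $\mu_0$ is carried by the unit sphere. We check \eqref{tight} for $\Psi_N^\Lambda$. Since $\varrho_N^{(1)}(0)$ converges in trace norm, \eqref{tight} holds for $\Psi_N$ at $t=0$. Let $\theta_R=\theta(x_1/R)$, where $\theta$ is smooth, vanishes on $B(0,1)$ and equals $1$ outside $B(0,2)$. The potential commutes with $\theta_R$, so that
\[
\Big|\frac d{dt}\|\theta_R\Psi_N(t)\|^2\Big|\le\frac CR\|\nabla_{x_1}\Psi_N(t)\|\le\frac CR.
\]
Writing $\chi(H_N/(\Lambda N))=\int\hat\chi(s)e^{isH_N/(\Lambda N)}ds$ with a Schwartz function $\hat\chi$, we deduce that
\[
\|\theta_R\Psi_N^\Lambda(t)\|\le C\|\theta_R\Psi_N\|+C(1+|t|)^{1/2}R^{-1/2}.
\]
Thus, in both cases of the theorem, Prop.~\ref{conv} applies to any subsequence of $(\Psi_N^\Lambda)$ which has a de Finetti measure $\mu_0^\Lambda$.

It remains to compare $\mu_0^\Lambda$ with $\mu_0$. By \eqref{close}, the $N$-body density matrices satisfy $\varrho_N-\varrho_N^\Lambda=\varrho_N^+-\varrho_N^-$, with $\varrho_N^\pm\ge0$ of equal trace, at most $C\Lambda^{-1/2}$. Along a further subsequence, $\varrho_N^\pm$ have de Finetti measures $\mu^\pm$ of mass at most $C\Lambda^{-1/2}$. Uniqueness in \eqref{dF} gives $\mu_0+\mu^-=\mu_0^\Lambda+\mu^+$. So $\mu_0$ and $\mu_0^\Lambda$ are $C\Lambda^{-1/2}$-close in total variation.

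Together with \eqref{close}, this shows that every weak-$*$ limit point of $\varrho_N^{(k)}(t)$ lies within $C\Lambda^{-1/2}$ of the right side of \eqref{limit} in trace norm. We let $\Lambda\to\infty$. The last assertion of the theorem holds because $\Phi_t^\nu$ preserves the unit sphere. \hfill$\square$

\medskip\noindent{\bf Proof of Cor.~\ref{low}}:
Write $\R^3=\R^d\times\R^{3-d}$ and regard $V_N$ as independent of the last variables $z$. By \eqref{FK}, its effective potential in $\R^3$ is $\nu_N\otimes dz$. Let $\chi$ be a normalized Gaussian in $z$ and $\chi_t=e^{it\Delta_z}\chi$. The state $\Psi_N\otimes\chi^{\otimes N}$ satisfies \eqref{A2} and evolves into $\Psi_N(t)\otimes\chi_t^{\otimes N}$.

In \eqref{hartree} with the measure $\nu\otimes dz$, the nonlinear potential does not depend on $z$. So the component of a solution orthogonal to $\chi_t$ has constant $L^2$ norm. The solution with datum $u_0\otimes\chi$ is therefore $u(t)\otimes\chi_t$, where $u$ is the solution of \eqref{hartree} in $\R^d$. Theorem \ref{main} now gives the result. \hfill$\square$

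\section{Energies and classification}

\subsection{Limit of the energies}

\noindent{\bf Proof of Thm.~\ref{energy}}:

\emph{Upper bound.} By a diagonal argument, we may take $u\in C_c^\infty$. Let $V$ first be regular, with the notation of Section \ref{sec.ins} and $\kappa=N^{1/6}$. Set
\[
J_n=\prod_{j\le n}u(x_j)\prod_{i<j\le n}f(x_i-x_j),\qquad\text{so that}\quad J_n(x,X)=u(x)F(x,X)J_{n-1}(X).
\]
The bounds \eqref{basic} hold for all $n\le N$, and they give
\begin{equation}\label{jas}
\|J_n-u\otimes J_{n-1}\|\le C\kappa^{-1}\|J_{n-1}\|.
\end{equation}
For large $N$, it follows that $\|J_n\|\ge(1-C\kappa^{-1})\|J_{n-1}\|>0$. Also, the state $J_N/\|J_N\|$ satisfies $\langle u,\varrho^{(1)}u\rangle\ge1-C\kappa^{-2}$.

By symmetry, $N^{-1}h_N(J_N)=\int(|\nabla_x(uF)|^2+\frac12WF^2|u|^2)|J_{N-1}|^2$. The bracket is at most
\[
|\nabla u|^2+\frac{|u|^2}2\sum_j\big(2|\nabla\omega_j|^2+V_jf_j^2\big)+2|u||\nabla u|\sum_j|\nabla\omega_j|+|u|^2\sum_{j\ne l}|\nabla\omega_j||\nabla\omega_l|.
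\]
To integrate a term which involves $x_j$, or $x_j$ and $x_l$, we bound $|J_{N-1}|$ by $|u(x_j)||J_{N-2}|$ or by $|u(x_j)u(x_l)||J_{N-3}|$. By \eqref{basic}, the last two terms contribute $O(\kappa^{-1})\|J_N\|^2$. For the second term we use \eqref{density}, integrate $\Delta(\omega^2)$ by parts, and apply \eqref{basic} and Lemma \ref{kappa}. The result is
\begin{equation}\label{up}
N^{-1}h_N(J_N)\le\big(\E_{Nm_V}(u)+CN^{-1/6}\big)\|J_N\|^2.
\end{equation}

For general $V_N$, apply this to $V_N^L$ and let $L\to\infty$ at fixed $N$. The functions $f$ decrease, so each $J_n$ converges in $L^2$, and \eqref{jas} persists. Inequality \eqref{up} passes to the limit, by lower semicontinuity of each truncated form and monotone convergence. The normalized limits condense on $u$ and have energy per particle at most $\E_{\nu_N}(u)+o(1)$.

\medskip\noindent\emph{Lower bound.} Passing to a subsequence, we may assume \eqref{A2} and $\nu_N\to\nu$. Lowering the potential lowers the energy, so by Lemma \ref{reduce} we may also assume that $V_N$ is regular.

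Let $\Xi=a(u)\Psi_N$. Then $\|\Xi\|_+\le C$ and $\|\Psi_N-u\otimes\Xi\|\to0$, and the one-particle density of $\Xi$ tends to $|u|^2$ in $L^1$. Fix $\phi\in C_c^\infty$ and $\kappa$, and put $\Theta=F\phi\,\Xi$ and $T=-\Delta_x+\frac12W\ge0$. By symmetry of $\Psi_N$,
\[
N^{-1}h_N(\Psi_N)=\|T^{1/2}\Psi_N\|^2\ge2\,\Re\langle\Psi_N,T\Theta\rangle-\langle\Theta,T\Theta\rangle.
\]
The second identity in \eqref{eqF}, with \eqref{basic} and Lemma \ref{three}, gives
\[
\|T\Theta-Z\|_{[6/5]}\le C\kappa^{-1/6},\qquad Z=(-\Delta\phi+\kappa^2S\phi)\,\Xi.
\]
Both $\Psi_N$ and $\Theta$ are bounded for $\|\cdot\|_{[6]}$. Since $F\le1$, $S\ge0$ and $\|1-F\|_{L^2(B)}\le C\kappa^{-1}$, we have $\Re\langle\Theta,Z\rangle\le\langle\phi\,\Xi,Z\rangle+C\kappa^{-1}$. At fixed $\kappa$, $Z$ is bounded in $L^2$, so we may replace $\Psi_N$ by $u\otimes\Xi$ in $\langle\Psi_N,Z\rangle$. Using \eqref{soft} and the convergence $U_N\to U_\infty$ from Prop.~\ref{conv}, Step 3, we find
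\[
\liminf_NN^{-1}h_N(\Psi_N)\ge\Re\big\langle2u-\phi,\,\big(-\Delta+\tfrac12U_\infty*|u|^2\big)\phi\big\rangle-C\kappa^{-1/6}.
\]
Letting $\kappa\to\infty$, and then $\phi\to u$ in $H^1$, we obtain $\E_\nu(u)$ on the right. This proves (i).

\medskip\noindent\emph{Necessity.} Suppose that (ii) fails for some $R$. Along a subsequence, $N$ times the total mass of $m_{V_N1_{|x|\le R}}$ then tends to infinity. Recall that $m_V(\R^3)=2\int\omega_V$. Given $M_0>0$, we truncate $V_N1_{|x|\le R}$ and multiply it by a constant in $(0,1)$. By monotone convergence and continuity in this constant, we obtain, for large $N$, regular potentials $V_N'\le V_N$ such that $\nu_N'$ has total mass $M_0$ and is supported in $\{|x|\le R\}$. They satisfy \eqref{A1}, and (i) applied to them gives
\[
\sup_NN^{-1}h_N(\Psi_N)\ge\frac{M_0}2\min_{|y|\le R}\int|u(x)|^2|u(x-y)|^2\,dx.
\]
The integral is continuous in $y$ and positive. Since $M_0$ is arbitrary, this contradicts \eqref{A2}. \hfill$\square$

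\subsection{Classification of the limits}\label{sub.class}

\noindent{\bf Proof of Thm.~\ref{class}}:

(i) Let $0<\varepsilon\le1$, and let $\alpha_y=\alpha_{-y}\ge0$ be bounded on $\varepsilon\Z^3$. Take $V_N=\infty$ on the balls $B(y,r_y)$, $r_y=\alpha_y/N$, and $V_N=0$ elsewhere. By \eqref{FK}, $\omega_{V_N}$ is the probability of hitting one of the balls before an independent exponential time of rate $2$. For a single ball this probability is
\[
\omega^y(x)=\min\Big(1,\frac{r_y}{|x-y|}\,e^{r_y-|x-y|}\Big).
\]
The expected number of balls which are hit is $\sum_y\omega^y$. The strong Markov property at the first hit gives, for large $N$,
\[
\omega_{V_N}\le\sum_y\omega^y\le(1+C/N)\,\omega_{V_N},
\]
with $C$ depending on $\varepsilon$ and $\sup\alpha_y$. Now $N\omega^y$ tends to $4\pi\alpha_yG_1(\cdot-y)$, and is at most $e$ times this function. Hence $\nu_N\to\nu^\varepsilon:=8\pi\sum_y\alpha_y\delta_y$. By \eqref{compare}, $\|\nu_N\|_\tb\le C\|\nu^\varepsilon\|_\tb$ for large $N$, with a universal constant.

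Given $\nu\in\mathscr N$, choose $8\pi\alpha_y=\int\vartheta((x-y)/\varepsilon)\,d\nu(x)$, where $\vartheta\in C_c$ is even, nonnegative, and its integer translates sum to $1$. Then $\nu^\varepsilon\to\nu$, and we conclude by letting $\varepsilon=\varepsilon_N$ tend to $0$ slowly enough.

\medskip
(ii) Adding a constant to $\nu$ only multiplies $\Phi_t^\nu(u)$ by a phase. If (c) holds, Theorem \ref{main} therefore gives the same limit along every subsequence for which $\nu_N$ converges. This proves (a). By Theorem \ref{energy}(i), (a) implies (b).

Assume (b), and let $\nu$, $\tilde\nu$ be two limit points. By Theorem \ref{main}, the solutions $u(t)=\Phi_t^\nu(g)$ and $\tilde u(t)=\Phi_t^{\tilde\nu}(g)$ define the same projection for small $t$. So $u(t)=z(t)\tilde u(t)$, where $z(t)=\langle g,u(t)\rangle/\langle g,\tilde u(t)\rangle$ is of class $C^1$ near $0$. Differentiating at $t=0$ in the sense of distributions, we get
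\[
\big((\nu-\tilde\nu)*g^2\big)g=i\dot z(0)\,g.
\]
Thus $(\nu-\tilde\nu)*g^2$ is constant. The Fourier transform of $g^2$ does not vanish, so $\nu-\tilde\nu$ is a multiple of the Lebesgue measure.

\medskip
(iii) Every subsequence has a further subsequence along which $\nu_N\to\nu$ for some $\nu$. Along it, both terms converge to $|\Phi_t^\nu(u)^{\otimes k}\rangle\langle\Phi_t^\nu(u)^{\otimes k}|$, by Theorem \ref{main} and Prop.~\ref{flow}. \hfill$\square$

\appendix
\section{The Hartree equation with a measure potential}

We prove Prop.~\ref{flow}. Since $\nu$ need not decay, we use Strichartz estimates on short time intervals together with a logarithmic Gronwall argument, as Burq, G\'erard and Tzvetkov \cite{BGT} do on compact manifolds.

Put $\mathcal N(u)=(\nu*|u|^2)u$. By \eqref{young} and H\"older's inequality, $\mathcal N:H^1\to L^2$ is locally Lipschitz and
\begin{equation}\label{Nu}
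\|\mathcal N(u)\|_{L^2}+\|\nabla\mathcal N(u)\|_{\ell^2L^{6/5}}\le C\|u\|_{H^1}^3.
\end{equation}
Every solution in $L^\infty(I;H^1)\cap W^{1,\infty}(I;H^{-1})$ conserves its $L^2$ norm.

\medskip\noindent\emph{A space-time bound}: Let $u$ be such a solution, and let $u_K=\Delta_Ku$, $K=1,2,4,\dots$, be its Littlewood-Paley pieces. Let $\chi_z$, $z\in\Z^3$, be the translates of a smooth cutoff equal to $1$ on the unit cube. Divide $I$ into $K$ equal intervals $J$. For $t_0\in J$, the endpoint Strichartz estimate \cite{KT} gives
\[
\|\chi_zu_K\|_{L^2(J;L^6)}\le C\Big(\|\chi_zu_K(t_0)\|_{L^2}+\|[\Delta,\chi_z]u_K\|_{L^1(J;L^2)}+\|\chi_z\Delta_K\mathcal N(u)\|_{L^2(J;L^{6/5})}\Big).
\]
We square, sum over $z$, average over $t_0\in J$, and sum over $J$. With \eqref{Nu}, this yields
\[
\int_I\|u_K\|^2_{\ell^2L^6}\,dt\le C_I\int_I\Big(K^{-1}\|u_K\|_{H^1}^2+K^{-2}\|u\|_{H^1}^6\Big)dt.
\]
Hence $\alpha_u(t)=\sum_KK\|u_K(t)\|_{\ell^2L^6}^2$ is integrable on $I$, with a bound in terms of $\|u\|_{L^\infty H^1}$. Bernstein's inequalities hold in the spaces $\ell^2L^q$, by Young's inequality for these spaces. They give
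\begin{equation}\label{split}
\|u_{\le K}\|_{\ell^2L^\infty}^2\le C\alpha_u(t)\log(2K),\qquad\|u_{>K}\|_{\ell^2L^3}\le CK^{-1/2}\|u\|_{H^1}.
\end{equation}

\medskip\noindent\emph{Uniqueness and continuity}: Let $u$, $\tilde u$ be two solutions, and put $w=u-\tilde u$ and $y=\|w\|^2$. The real potential $\nu*|u|^2$ does not contribute to $\dot y$. So \eqref{young}, \eqref{split} and the bound on $w$ in $\ell^2L^6$ give, for every $K$,
\[
|\dot y|\le C\big(\|uw\|_{\ell^1L^2}+\|\tilde uw\|_{\ell^1L^2}\big)^2\le C(\alpha_u+\alpha_{\tilde u})\log(2K)\,y+CK^{-1}.
\]
On an interval where $C\int(\alpha_u+\alpha_{\tilde u})\le1/2$, Gronwall's lemma yields $y(t)\le(2K)^{1/2}(y(t_0)+CK^{-1})$. Optimizing in $K$, we get $y(t)\le Cy(t_0)^{1/2}$. The number of such intervals needed to cover $I$ is controlled by the $H^1$ bounds. This proves uniqueness, and the continuity of the flow once it exists.

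\medskip\noindent\emph{Existence and dependence on $\nu$}: If $\nu$ has a density in $W^{1,\infty}$, then $\mathcal N$ is locally Lipschitz on $H^1$, and there are global solutions with conserved mass and energy. Any $\nu\in\mathscr N$ is a limit of such measures, by mollification.

It therefore suffices to consider $\nu_n\to\nu$ and solutions $u_n$ with datum $u_0$, such that $\|\nabla u_n(t)\|^2\le\E_{\nu_n}(u_0)$. They are bounded in $L^\infty H^1\cap W^{1,\infty}H^{-1}$. They are also tight in $L^2$ on bounded time intervals, because $|\frac d{dt}\|\theta(\cdot/R)u_n\|^2|\le C/R$ for a smooth cutoff $\theta$. By Ascoli's theorem, a subsequence converges to some $u$ in $C(\bar I;L^2)$, and by interpolation in $C(\bar I;\ell^2L^4)$. By \eqref{young}, $\nu_n*|u_n|^2\to\nu*|u|^2$ in $L^2_{\rm loc}$ at each time, with uniform bounds. So $u$ solves \eqref{hartree}, and $\|\nabla u(t)\|^2\le\E_\nu(u_0)$. By uniqueness, the whole sequence converges. \hfill$\square$

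\end{document}
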